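# Anosov surgeries on the figure-eight knot and on other fibered knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which Dehn surgeries $M(p/q)$ on the figure-eight knot carry an Anosov flow: they are exactly those with $q\equiv 1 \pmod p$. This corrects a theorem of Yu, according to which only the integral surgeries do. For example, every homology sphere $M(1/n)$, $n\neq0$, carries an Anosov flow. Our construction applies to all arborescent Hopf plumbings. A variant shows that, for every nontrivial fibered knot in an integral homology sphere, all but finitely many $1/n$-surgeries carry Anosov flows.

## 1. Introduction

A smooth nonsingular vector field $X$ on a closed $3$-manifold $M$ generates an *Anosov flow* if there is an invariant splitting $TM=E^s\oplus\mathbb RX\oplus E^u$ in which $E^s$ is exponentially contracted and $E^u$ is exponentially expanded. Such flows were classified on torus bundles by Plante [Pl] and on circle bundles by Ghys [Gh]. Gabai–Li [GL] and Bowden–Colin [BC] recently proved that a closed hyperbolic $3$-manifold carries only finitely many of them. Their theorems do not tell us which hyperbolic manifolds carry one, and the surgeries on the figure-eight knot are the basic test case for that question.

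**Definition 1.1.** Let $N$ be the exterior of the figure-eight knot, with meridian $\mu$ and longitude $\lambda$ on $T=\partial N$. For $r=p/q$, with $p,q$ coprime and $q\ge1$, let $M(r)$ be the Dehn filling of $N$ along $p\mu+q\lambda$.

The manifold $M(r)$ is hyperbolic unless $r\in\{0,\pm1,\pm2,\pm3,\pm4\}$ [Th]. Since the knot is amphichiral, $M(-r)$ is $M(r)$ with the opposite orientation. Goodman [Go] constructed an Anosov flow on $M(r)$ for every $r\in\mathbb Z$. The main theorem of Yu [Yu] asserts that these flows are unique, and that $M(r)$ carries no Anosov flow when $r\notin\mathbb Z$.

### 1.1. Main results

The second assertion turns out to be false. The correct statement is the following.

**Theorem 1.2.** *The manifold $M(p/q)$ carries an Anosov flow if and only if $p$ divides $q-1$. Equivalently, $M(r)$ carries an Anosov flow if and only if*
$$r\in\mathbb Z\qquad\text{or}\qquad r=\pm\frac{p}{pk+1}\quad\text{for some integers } p,k\ge1 .$$

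**Remark 1.3.** The simplest counterexample to the assertion in [Yu] is $M(1/2)$. It is obtained by two Goodman surgeries from the geodesic flow of a hyperbolic torus with one cone point of order $2$. Checking this requires only Theorem 2.1 and Sections 3.1 and 3.2.

The stable foliations of these examples are transverse to the core of the filling. They therefore belong to the case of meridian discs, treated in Section 6.1 of the arXiv version of [Yu]. There, all complementary regions of a train track on $T$ are joined through a single ball in the solid torus. We suspect that this is the faulty step, because different regions might lie in different gaps between the discs. We have not examined the thesis of Schwider on which that argument rests, and we use no result from it or from [Yu].

Every $M(r)$ carries a taut foliation [Ro]. So the following consequence drawn in [Yu] remains true, with a smaller set of slopes.

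**Corollary 1.4.** *If $p$ does not divide $q-1$, then $M(p/q)$ is a hyperbolic manifold which carries a taut foliation and no Anosov flow.*

The existence half of Theorem 1.2 is a case of a general phenomenon. A knot in $S^3$ is an *arborescent Hopf plumbing* if it bounds a surface obtained by plumbing positive and negative Hopf bands along a tree. All nontrivial fibered two-bridge knots are of this kind.

**Theorem 1.5.** *Let $K\subset S^3$ be an arborescent Hopf plumbing of genus $g\ge1$. Let $q\ge1$, with $(g,q)\ne(1,1)$. If $p$ divides $(2g-1)q-1$, then $p/q$-surgery on $K$ carries an Anosov flow.*

For small slopes we need no hypothesis on the monodromy.

**Theorem 1.6.** *Let $K$ be a fibered knot of genus $g\ge1$ in an integral homology sphere. There is $\varepsilon>0$ such that $p/q$-surgery on $K$ carries an Anosov flow whenever $q\geq 1$, $0<|p/q|<\varepsilon$ and $p$ divides $(2g-1)q-1$. In particular, $1/n$-surgery on $K$ carries an Anosov flow for all but finitely many $n\in\mathbb Z$.*

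We do not determine the number of Anosov flows on $M(r)$ at the new slopes; see Remark 5.3.

### 1.2. The ideas of the proofs

Let $F$ be the fiber surface. If the monodromy is the identity, the fillings in Theorems 1.5 and 1.6 are fiberwise covers of the unit tangent bundle of an orbifold, obtained by capping $F$ with a cone of order $q$. We insert the monodromy either by surgery on closed geodesics (Theorem 1.5), or by letting the metric vary slowly along the fibers (Theorem 1.6).

Cutting and regluing geodesic flows goes back to Handel and Thurston [HT]. Béguin, Bonatti, Ma and Yu [BBMY] realize Dehn twists by surgery on periodic orbits in order to treat closed fibered manifolds. The closest earlier construction is that of Pinsky and Salmoiraghi [PS]. They build flows with arbitrarily many vertical twists on surface bundles with boundary, including $N$, and glue these pieces along their boundary tori. We close the boundary with a solid torus instead.

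For the converse, we first show that the invariant foliations are orientable unless $p=0$ or $|p|=2$. This uses the ideal triangulation of $N$, together with a circle action in the manner of Calegari and Dunfield [CD]. An orientable flow gives universally tight contact structures of both signs with zero Euler class. We then compute Euler classes in Conway and Min's classification of tight contact structures on $M(r)$ [CM]. Congruences of the kind we obtain also appear in Hu's work on Euler classes of taut foliations [Hu].

### 1.3. Outline of the article

Section 2 states the known results that we use. Section 3 contains the constructions and proves Theorems 1.5 and 1.6. Section 4 deals with orientability. Section 5 proves Theorem 1.2.

## 2. Anosov flows and contact structures

All $3$-manifolds are orientable. For an Anosov flow, the bundle $E^s\oplus E^u\cong TM/\mathbb RX$ is then orientable, so $E^s$ and $E^u$ have the same orientation character $w:\pi_1(M)\to\mathbb Z/2$. We call the flow *orientable* if $w=0$.

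### 2.1. Two ways of obtaining Anosov flows

If the local stable manifold of a periodic orbit is an annulus, it defines the *stable framing* of that orbit.

**Theorem 2.1** (Goodman [Go]; see also [Fr, Sh]). *Take finitely many periodic orbits of a transitive Anosov flow, each with an annular local stable manifold. On each of them, perform Dehn surgery along any slope that meets the stable framing exactly once. The resulting manifold carries an Anosov flow.*

We also use the standard cone criterion, expressed with quadratic forms (see [Woj]).

**Proposition 2.2.** *Let $X$ be a nonsingular vector field on a closed $3$-manifold. Let $\beta,\omega$ be pointwise independent $1$-forms vanishing on $X$, and let $Q=\beta\omega$ be their symmetric product. If $L_XQ$ is positive definite on $TM/\mathbb RX$, then $X$ is Anosov.*

### 2.2. The orbit space

Let $X$ be an Anosov flow on $M$. Then $M$ is aspherical, and the orbit space $\mathcal P$ of the lifted flow on $\widetilde M$ is a plane [Ba, Fe1]. The group $\pi_1(M)$ acts on $\mathcal P$ preserving the orientation.

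The weak stable foliation projects to an invariant foliation of $\mathcal P$ by properly embedded lines. The stabilizer of each leaf is trivial or infinite cyclic. An element $g$ that preserves a leaf exchanges its two sides exactly when $w(g)\neq0$.

The action extends to a compactification $\mathcal P\cup S^1_\infty$, which is a closed disc [Fe2].

### 2.3. Contact structures

**Theorem 2.3** (Mitsumatsu [Mi], Eliashberg–Thurston [ET]). *An orientable Anosov vector field is tangent to a positive contact structure $\xi_+$ and to a negative contact structure $\xi_-$. Both are coorientable and universally tight.*

Put
$$\mathcal R=\mathbb Q\cap\big((-\infty,-4)\cup[-3,0)\cup[1,4)\cup[5,\infty)\big).$$
A certain overtwisted contact structure on $S^3$ contains Legendrian figure-eight knots $L_n^\pm$, $n\in\mathbb Z$, with
$$tb(L_n^\pm)=n,\qquad rot(L_n^\pm)=\mp(n-1),$$
such that $L^\pm_{n-1}$ is a stabilization of $L^\pm_n$ [CM, §2.5]. A *negative contact surgery* on a Legendrian knot $L$ replaces a standard neighborhood of $L$ by a tight solid torus whose meridian has slope $r<tb(L)$.

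**Theorem 2.4** (Conway–Min [CM, Theorem 1.1 and §4]). *Let $r\in\mathcal R$. Up to isotopy, every positive tight contact structure on $M(r)$ is obtained by negative contact surgery on one of the following:*

1. *a Legendrian figure-eight knot in the standard contact $S^3$;*
2. *one of the knots $L_n^\pm$.*

By Etnyre and Honda [EH], every knot in case 1 is obtained by stabilizing the Legendrian figure-eight knot with $tb=-3$ and $rot=0$.

We need one fact about solid tori. A convex torus with essential dividing curves has a preferred homotopy class of nowhere zero sections of the contact structure, represented by the tangents to a Legendrian ruling. Relative Euler classes are taken with respect to this class.

**Theorem 2.5** (Honda [Ho, §4.2 and §5.1]). *Let $V$ be a universally tight solid torus with convex boundary and two dividing curves, each meeting the meridian $d\geq1$ times. Then the relative Euler class takes the value $\pm(d-1)$ on a meridian disc.*

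## 3. Construction of Anosov flows

Let $F$ be a compact oriented surface of genus $g\ge1$ with one boundary component, and put $a=2g-1$. For a diffeomorphism $\varphi$ of $F$ that is the identity near $\partial F$, let
$$N_\varphi=F\times\mathbb R\,/\,(x,t+1)\sim(\varphi(x),t).$$
On $\partial N_\varphi$, let $\lambda=\partial F\times\{0\}$ and $\mu=\{x\}\times\mathbb R/\mathbb Z$. Write $N_\varphi(p/q)$ for the filling along $p\mu+q\lambda$.

If $\varphi$ is the monodromy of a fibered knot, then $\mu$ and $\lambda$ are its meridian and longitude. Reversing $t$ gives
$$N_{\varphi}(-p/q)\cong N_{\varphi^{-1}}(p/q).\tag{1}$$
We prove each construction for a class of monodromies closed under inversion. By (1), orientation conventions then play no role, and it suffices to treat $p>0$. So throughout this section
$$aq-1=pk,\qquad p,q,k\ge1.\tag{2}$$

### 3.1. Fiberwise covers

Let $O=F\cup D$ be a closed Riemannian orbifold, where $D=\widetilde D/(\mathbb Z/q)$ is a disc with one cone point of order $q$. Its unit tangent bundle $UO$ is a smooth manifold, and $UD$ is a solid torus.

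Choose a unit vector field $Z$ on $F$. The angle $\theta$ measured from $Z$ identifies $UF$ with $F\times\mathbb R/2\pi\mathbb Z$. We identify $N_{\mathrm{id}}$ with $F\times\mathbb R/2\pi k\mathbb Z$ by $\theta=2\pi kt$, and we orient $\lambda$ as the boundary of $D$.

**Lemma 3.1.** *The $k$-fold covering $N_{\mathrm{id}}\to UF$ extends to an unbranched covering $N_{\mathrm{id}}(p/q)\to UO$.*

*Proof.* In $\partial UF$, let $h$ be the class of a fiber, and let $\lambda_0$ be the class of the section $Z$ over $\partial D$.

Regard $D$ as an ordinary disc. By the Poincaré–Hopf theorem, $Z$ turns $2-2g$ times along $\partial D$ relative to a constant direction, whereas the tangent to $\partial D$ turns once. So the tangent lift of $\partial D$ has class $\lambda_0+ah$.

A meridian of $UD$ is the image of a constant direction along $\partial\widetilde D$. It runs $q$ times around $\partial D$ and turns $-1$ times relative to the tangent. Its class is therefore
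$$q(\lambda_0+ah)-h=q\lambda_0+pk\,h .$$
The covering sends $\lambda$ to $\lambda_0$ and $\mu$ to $kh$. Hence it maps the simple closed curve $p\mu+q\lambda$ homeomorphically onto a meridian, and it extends over the solid tori without branching. ∎

### 3.2. Arborescent plumbings

A *tree of curves* in $F$ is a family $c_1,\dots,c_{2g}$ of simple closed curves with the following properties:

- any two are disjoint or cross transversely at one point, and there are no triple points;
- their intersection graph is a tree;
- $F$ is a regular neighborhood of their union.

The classes $[c_i]$ then form a basis of $H_1(F;\mathbb Z)$. We write $\tau_i$ for the Dehn twist along $c_i$. The numbering of the curves is arbitrary.

**Proposition 3.2.** *Let $c_1,\dots,c_{2g}$ be a tree of curves, and let $\varphi=\tau_{2g}^{n_{2g}}\cdots\tau_1^{n_1}$ with $n_i\in\mathbb Z$. If (2) holds, then $N_\varphi(p/q)$ carries an Anosov flow.*

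*Proof.* **The metric.** The union of the curves is a $4$-valent graph with $a$ vertices. Its complement in the capped surface is one polygon with $4a$ sides.

Build this polygon from $4a$ congruent hyperbolic isosceles triangles with a common apex, with base angles $\pi/4$ and apex angle $\pi/(2aq)$. Such triangles exist because $aq>1$ by (2). The polygon is regular and right-angled, and it has a cone point of angle $2\pi/q$ at its center. Gluing its sides gives a hyperbolic orbifold $O$ in which the $c_i$ are closed geodesics.

Identify $F$ with the complement of a small disc $D$ around the cone point. By Lemma 3.1, the geodesic flow of $O$ lifts to a transitive Anosov flow on $N_{\mathrm{id}}(p/q)$, for any choice of $Z$.

**The orbits.** Orient the $c_i$. Rotating $Z$ by a map $F\to S^1$ changes the winding numbers of the $c_i$ by the values of an arbitrary class in $H^1(F;\mathbb Z)$. Since the $[c_i]$ form a basis, we can choose $Z$ so that all these winding numbers vanish. The angle from $Z$ to the tangent of $c_i$ is then a continuous function $\theta_i:c_i\to\mathbb R$, defined up to an additive constant in $2\pi\mathbb Z$.

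At a crossing $x\in c_i\cap c_j$, the difference $\theta_j(x)-\theta_i(x)$ is not in $2\pi\mathbb Z$. The intersection graph is a tree, so we can choose the constants one at a time to arrange that
$$0<\theta_j(x)-\theta_i(x)<2\pi\qquad\text{whenever } x\in c_i\cap c_j \text{ and } i<j.\tag{3}$$
The graphs $\hat c_i$ of the functions $\theta_i$ in $F\times\mathbb R/2\pi k\mathbb Z$ are disjoint periodic orbits of the lifted flow. The vector field $\partial_\theta$ is transverse to the weak stable foliation of a geodesic flow. Hence the local stable manifold of $\hat c_i$ is an annulus, and $\partial_\theta$ defines its stable framing.

**The surgeries.** Choose constants $0<s_1<\dots<s_{2g}<2\pi$. The functions $(1-u)\theta_i+us_i$ satisfy (3) for every $u\in[0,1]$. Their graphs thus give an isotopy of links from $\bigcup\hat c_i$ to $\bigcup c_i\times\{s_i\}$.

The field $\partial_\theta$ stays transverse to the curves during this isotopy. So the stable framing of $\hat c_i$ is carried to the framing of $c_i\times\{s_i\}$ by the surface $F\times\{s_i\}$.

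Surgery on $c_i\times\{s_i\}$ along a slope meeting that framing once amounts to cutting along $F\times\{s_i\}$ and regluing by a power of $\tau_i$. Every power occurs in this way, and the boundary torus is not affected. So suitable surgeries on the $\hat c_i$ turn $N_{\mathrm{id}}(p/q)$ into $N_\varphi(p/q)$, and Theorem 2.1 applies. ∎

*Proof of Theorem 1.5.* The cores of the Hopf bands form a tree of curves in the fiber. The monodromy is a product of one positive or negative twist along each core, in some order [St]. Its inverse has the same form, for the opposite numbering. Since $(2g-1)q-1>0$, Proposition 3.2 and (1) give the result for both signs of $p$. ∎

As a check, take the trefoil and $p=\pm1$. The manifolds obtained are the Brieskorn spheres $\Sigma(2,3,6q\pm1)$, $q\ge2$. These are indeed fiberwise covers of unit tangent bundles of hyperbolic triangle orbifolds.

### 3.3. Arbitrary monodromy

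Now let $\varphi$ be the monodromy of a fibered knot in an integral homology sphere. Then $\varphi^*-1$ is invertible on $H^1(F;\mathbb Z)$. We use only this property, which $\varphi^{-1}$ shares.

**Lemma 3.3.** *After an isotopy of $\varphi$ relative to $\partial F$, there are smooth families, indexed by $t\in\mathbb R$, of metrics $h_t$ of curvature $-1$ on $F$ and of $h_t$-unit vector fields $Z_t$, such that:*

1. *$h_{t+1}=\varphi^*h_t$ and $Z_{t+1}=\varphi^*Z_t$;*
2. *on a collar of $\partial F$, both families are independent of $t$;*
3. *on this collar the metric is $d\rho^2+\psi_0^2e^{2\rho}d\sigma^2$, where $\psi_0>0$ is a constant, $\sigma\in\mathbb R/2\pi\mathbb Z$, and $\rho\geq0$ is the distance to $\partial F$.*

*Proof.* Take a complete hyperbolic surface of genus $g$ with one cusp. Let $(F,h_0)$ be the complement of a cusp neighborhood bounded by a short horocycle.

Write $\varphi$, up to isotopy, as a product of Dehn twists along nonseparating curves. Perform the corresponding full Fenchel–Nielsen twists one after another, each along the geodesic representative for the current metric. Simple closed geodesics stay outside the cusp neighborhood of boundary length $1$. We therefore get a path of hyperbolic metrics from $h_0$ to $\varphi^*h_0$ that is constant on a collar of $\partial F$.

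The homotopy classes of nowhere zero vector fields on $F$ form an affine space over $H^1(F;\mathbb Z)$. The map $\varphi$ acts on it affinely, with linear part $\varphi^*$. Since $\varphi^*-1$ is invertible, some field $Z_0$ is homotopic to $\varphi^*Z_0$.

The angle between these two fields lifts to a real function on $F$. It is constant on the collar, which is connected, and we may take this constant to be zero. So the two fields are homotopic relative to the collar.

Make both paths stationary near their ends, rescale the vector fields to unit length, and extend to $t\in\mathbb R$ by item 1. ∎

*Proof of Theorem 1.6.* We show that $N_\varphi(p/q)$ carries an Anosov flow whenever (2) holds, $q>1/\psi_0$, and $k$ exceeds a constant depending only on the families in Lemma 3.3. This suffices, because $0<p/q<\varepsilon$ implies $q>1/\varepsilon$ and $k\ge (q-1)/p>1/\varepsilon-1$.

**The flow on $N_\varphi$.** Let $e^1,e^2$ be the oriented $h_t$-orthonormal coframe with $e^1(Z_t)=1$ and $e^2(Z_t)=0$, and let $\eta$ be its connection form. On each fiber,
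$$de^1=\eta\wedge e^2,\qquad de^2=-\eta\wedge e^1,\qquad d\eta=e^1\wedge e^2 .$$
Extend these three forms by zero on $\partial_t$. They descend to $N_\varphi$. Put $\theta=2\pi kt$ and
$$\alpha=\cos\theta\,e^1+\sin\theta\,e^2,\qquad \beta=-\sin\theta\,e^1+\cos\theta\,e^2,\qquad \omega=d\theta+\eta .$$
This is a coframe on $N_\varphi$. Define $X$ by $\alpha(X)=1$ and $\beta(X)=\omega(X)=0$.

With dots denoting $t$-derivatives, we have
$$d\beta=-\omega\wedge\alpha+dt\wedge(-\sin\theta\,\dot e^1+\cos\theta\,\dot e^2),\qquad d\omega=\alpha\wedge\beta+dt\wedge\dot\eta .$$
The forms $\eta,\dot\eta,\dot e^1,\dot e^2$ are combinations of $\alpha$ and $\beta$, with coefficients bounded independently of $k$. Moreover $dt=(\omega-\eta)/2\pi k$. Cartan's formula therefore gives
$$L_X\beta=\omega+O(1/k),\qquad L_X\omega=\beta+O(1/k).$$
The error terms vanish on $X$, so they are combinations of $\beta$ and $\omega$, with coefficients $O(1/k)$. Consequently
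$$L_X(\beta\omega)=\beta^2+\omega^2+O(1/k),$$
which is positive definite on $TN_\varphi/\mathbb RX$ for all large $k$.

**The solid torus.** Since $\psi_0>1/q$, we can choose $\rho_q>0$ with $1/q<\psi_0/\rho_q<\psi_0$. Then $\psi(\rho)=\psi_0e^\rho$ extends to a smooth function on $[-\rho_q,0]$ such that

- $\psi>0$ and $\psi''>0$ on $(-\rho_q,0]$;
- $\psi(\rho)=q^{-1}\sinh(\rho+\rho_q)$ near $-\rho_q$.

The metric $d\rho^2+\psi^2d\sigma^2$ caps off the collar with a disc $D$ that has one cone point of order $q$. Its curvature $\kappa=-\psi''/\psi$ is negative everywhere.

Over the collar nothing depends on $t$. There, $N_\varphi$ is the $k$-fold fiberwise cover of the unit tangent bundle, $X$ is the lifted geodesic field, and $\alpha,\beta,\omega$ are the lifts of the canonical forms. Glue in the solid torus covering $UD$ given by Lemma 3.1. The result is $N_\varphi(p/q)$.

The field $X$ and the forms $\beta,\omega$ extend over this solid torus, where the structure equations give
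$$L_X(\beta\omega)=\omega^2-\kappa\beta^2 .$$
This is positive definite as well. By Proposition 2.2, $X$ is Anosov. ∎

## 4. Orientability of Anosov flows on $M(r)$

**Proposition 4.1.** *If $p\ne0$ and $M(p/q)$ carries a non-orientable Anosov flow, then $|p|=2$.*

Fix such a flow on $M=M(p/q)$, and put $G=\pi_1(M)$. The group $\pi_1(N)$ surjects onto $G$, and hence acts on the orbit space $\mathcal P$. The image of $\pi_1(T)$ in $G$ is generated by the class $\gamma$ of the core of the filling. Since $\mu$ generates $H_1(M)=\mathbb Z/p$ and $w\neq0$, we have $w(\mu)\ne0$.

We use the following features of the decomposition of the interior of $N$ into two regular ideal tetrahedra [Th].

- **(T1)** There are four faces and two edges, $A$ and $B$. The sides of two faces are $A,A,B$, and the sides of the other two are $A,B,B$.
- **(T2)** In the upper half-space, let $\pi_1(T)$ fix $\infty$. The tetrahedra with a vertex at $\infty$ project to the equilateral tiling of $\mathbb C$ with vertex set $\mathbb Z[e^{i\pi/3}]$, and $\mu$ acts by $z\mapsto z+1$. The induced triangulation of $T$ has $8$ triangles and $12$ edges. These edges correspond to the $12$ corners of the four faces.

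**Lemma 4.2.** *The element $\gamma$ has no fixed point in $\mathcal P$.*

*Proof.* Suppose it has one, and let $l$ be the stable leaf through it. Then $\pi_1(T)$ preserves $l$, and $\mu$ exchanges the two sides of $l$. To each ideal vertex $v=g\cdot\infty$ of the lifted triangulation, assign the leaf $l_v=g\cdot l$. This assignment is well defined and equivariant.

We claim that the two ends of any edge receive different leaves. Otherwise the two ends receive the same leaf for every lift of $A$, or for every lift of $B$. By (T1), the same then holds for all edges. So all the $l_v$ coincide, and $G$ stabilizes $l$. This makes $G$ cyclic, which is impossible for a closed aspherical $3$-manifold.

Call the corner at $v$ of a lifted face $uvu'$ *separating* if $l_v$ separates $l_u$ from $l_{u'}$. This notion is invariant under $\pi_1(N)$. Among three disjoint properly embedded lines, at most one separates the other two. So each face has at most one separating corner, and at most $4$ of the $12$ edges of $T$ are separating.

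Now color each vertex $z$ of the tiling by the side of $l=l_\infty$ that contains $l_z$. An edge of the tiling is separating exactly when its ends have different colors. Since $l_{z+1}=\mu\cdot l_z$, the vertices $z$ and $z+1$ always have different colors.

Every triangle of the tiling has a side of the form $[z,z+1]$, so it has exactly two separating sides. Hence $T$ has $8\cdot2/2=8$ separating edges, a contradiction. ∎

*Proof of Proposition 4.1.* Let $e\in H^2(M;\mathbb Z)\cong\mathbb Z/p$ be the Euler class of the action of $G$ on $S^1_\infty$. We compute it in two ways.

First, consider the disc bundle $\big(\widetilde M\times(\mathcal P\cup S^1_\infty)\big)/G$ over $M$. The projection $\widetilde M\to\mathcal P$ defines a section of it, with normal bundle $TM/\mathbb RX\cong E^s\oplus E^u$. So $e$ is the Euler class of $E^s\oplus E^u\cong E^s\otimes\mathbb C$, which is the integral Bockstein of $w$. Since $w\neq0$ and $H^1(M;\mathbb Z)=0$, we obtain
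$$e\ne0,\qquad 2e=0.\tag{4}$$

Second, by Lemma 4.2 and Brouwer's fixed point theorem, $\gamma$ fixes a point of $S^1_\infty$. Hence so do $\mu$ and $\lambda$. As $H^2(N;\mathbb Z)=0$, the action of $\pi_1(N)$ on the circle lifts to $\mathbb R$, and the lifts of $\mu$ and $\lambda$ have integral translation numbers. After changing the lift by a homomorphism $\pi_1(N)\to\mathbb Z$, we may assume that $\mu$ has translation number $0$.

Let $m$ be the translation number of $\lambda$. The knot has genus one, so $\lambda$ is a commutator in $\pi_1(N)$. The Milnor–Wood inequality [Wo] gives $|m|\le1$.

The element $\mu^p\lambda^q$ acts trivially on the circle, and its lift is the translation by $qm$. Thus $e=\pm qm$ in $\mathbb Z/p$. By (4), $m\ne0$ and $p$ divides $2q$. So $p$ divides $2$, and $e\neq0$ forces $|p|=2$. ∎

## 5. The proof of Theorem 1.2

### 5.1. Euler classes of universally tight contact structures

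In this subsection, $M=M(p/q)$ is aspherical, and $\xi$ is a positive, cooriented, universally tight contact structure on $M$ with a nowhere zero section $X$.

**Lemma 5.1.** *Let $L$ be a Legendrian figure-eight knot in some contact $S^3$, with $t=tb(L)>p/q$. Suppose that $(M,\xi)$ is obtained from the exterior of a standard neighborhood of $L$ by attaching a contact solid torus $V$ with meridian $p\mu+q\lambda$. Then*
$$q\cdot rot(L)\equiv\pm(tq-1)\pmod p .$$

*Proof.* The core of $V$ is nontrivial in $\pi_1(M)$, since killing it kills $\mu$ and hence the whole group. As $\pi_1(M)$ is torsion free, the core has infinite order. So the universal cover of $V$ embeds in $\widetilde M$, and $\xi|_V$ is universally tight.

Write the standard neighborhood of $L$ as $D^2\times S^1$ with contact form $\cos z\,dx-\sin z\,dy$. The section $\partial_z$ is tangent to $L$, and on the boundary torus $T$ it represents the preferred homotopy class. Let $c\in H^1(T;\mathbb Z)$ measure the rotation of $X$ relative to $\partial_z$ in $\xi|_T$.

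The section $X$ trivializes $\xi$ over a Seifert surface in the exterior. Therefore $c(\lambda)=\pm rot(L)$.

The torus $T$ has two dividing curves of slope $t$, and each meets the meridian of $V$ in $d=tq-p$ points. Since $X$ does not vanish on $V$, Theorem 2.5 gives
$$p\,c(\mu)+q\,c(\lambda)=\pm(tq-p-1).$$
Reducing modulo $p$ proves the lemma. ∎

**Proposition 5.2.** *If moreover $p/q\in\mathcal R$, then $q\equiv1\pmod p$.*

*Proof.* We go through the two cases of Theorem 2.4. Note first that if $L$ is a stabilization of $L'$, then a standard exterior of $L$ contains a standard exterior of $L'$, and the two differ by a collar. So whenever Lemma 5.1 applies to $L$, it also applies to $L'$.

In case 1 we have $p/q<-3$, and hence $p/q<-4$ by the definition of $\mathcal R$. Apply the lemma to the knot with $tb=-3$ and $rot=0$. It shows that $p$ divides $3q+1$. This is impossible, because $|p|>4q\ge3q+1$.

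In case 2 the lemma applies to $L_n^\pm$ for all sufficiently large $n$. For each such $n$,
$$(n-1)q\equiv\pm(nq-1)\pmod p .$$
If the plus sign occurs for some $n$, then $q\equiv1\pmod p$. Otherwise $(2n-1)q\equiv1\pmod p$ for two consecutive values of $n$, so $p$ divides $2q$. Then $p$ divides $2$, and again $q\equiv1\pmod p$, because $p$ and $q$ are coprime. ∎

### 5.2. End of the proof

*Proof of Theorem 1.2.* Suppose that $p$ divides $q-1$. If $q=1$, then $M(p/q)$ carries Goodman's flow, which is the suspension flow when $p=0$. If $q\ge2$, we apply Theorem 1.5 with $g=1$, since the figure-eight knot is the plumbing of one positive and one negative Hopf band.

Conversely, suppose that $M(r)$ carries an Anosov flow $X$, where $r=p/q$. There is nothing to prove if $q=1$, so assume $r\notin\mathbb Z$.

If $X$ is not orientable, then $|p|=2$ by Proposition 4.1. So $q$ is odd, and $p$ divides $q-1$.

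If $X$ is orientable, Theorem 2.3 gives a positive contact structure $\xi_+$ on $M(r)$. It also gives $\xi_-$, which we regard as a positive contact structure on $-M(r)\cong M(-r)$. Both are universally tight, and $X$ is a nowhere zero section of both.

At least one of $r$ and $-r$ lies in $\mathcal R$. Indeed, $|r|\in\mathcal R$ unless $|r|\in(0,1)\cup(4,5)$, and in that case $-|r|\in\mathcal R$. Applying Proposition 5.2 to the corresponding contact structure shows that $p$ divides $q-1$. ∎

**Remark 5.3.** The proof in [Yu] of uniqueness at integral slopes also passes through the case discussed in Remark 1.3. For the hyperbolic ones, uniqueness can be recovered from the preprint [BC]. Theorem 1.2 there says that the isotopy classes of $\xi_+$ and $\xi_-$ determine an Anosov flow on a hyperbolic manifold up to orbit equivalence, where the direction of time is disregarded.

Let $n\ge5$. Every Anosov flow on $M(n)$ is orientable, by Proposition 4.1. By [CM], $M(-n)$ has exactly one universally tight contact structure. The two tight structures on $M(n)$ are the Legendrian surgeries on $L^\pm_{n+1}$. These knots differ only in orientation, so the two structures are related by an orientation-preserving diffeomorphism. Hence the Anosov flow on $M(\pm n)$ is unique.

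This argument does not reach the slopes $p/(pk+1)$, which lie outside $\mathcal R$. We do not know whether the flows at those slopes are unique, nor whether non-orientable flows exist when $|p|=2$.

## References

[Ba] T. Barbot, *Caractérisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles*, Ergodic Theory Dynam. Systems 15 (1995).

[BBMY] F. Béguin, C. Bonatti, B. Ma, B. Yu, *Construction of Anosov flows on fibered hyperbolic 3-manifolds*, arXiv:2603.06105.

[BC] J. Bowden, V. Colin, *On the finiteness of Anosov flows on 3-manifolds via contact geometry*, arXiv:2609.03700.

[CD] D. Calegari, N. Dunfield, *Laminations and groups of homeomorphisms of the circle*, Invent. Math. 152 (2003).

[CM] J. Conway, H. Min, *Classification of tight contact structures on surgeries on the figure-eight knot*, Geom. Topol. 24 (2020); arXiv:1901.06066.

[EH] J. Etnyre, K. Honda, *Knots and contact geometry I: torus knots and the figure eight knot*, J. Symplectic Geom. 1 (2001).

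[ET] Y. Eliashberg, W. Thurston, *Confoliations*, University Lecture Series 13, Amer. Math. Soc., 1998.

[Fe1] S. Fenley, *Anosov flows in 3-manifolds*, Ann. of Math. 139 (1994).

[Fe2] S. Fenley, *Ideal boundaries of pseudo-Anosov flows and uniform convergence groups with connections and applications to large scale geometry*, Geom. Topol. 16 (2012).

[Fr] D. Fried, *Transitive Anosov flows and pseudo-Anosov maps*, Topology 22 (1983).

[Gh] É. Ghys, *Flots d'Anosov sur les 3-variétés fibrées en cercles*, Ergodic Theory Dynam. Systems 4 (1984).

[GL] D. Gabai, L. Q. Li, *Finiteness of Anosov and pseudo-Anosov flows on hyperbolic 3-manifolds*, arXiv:2610.24190.

[Go] S. Goodman, *Dehn surgery on Anosov flows*, in Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983.

[Ho] K. Honda, *On the classification of tight contact structures I*, Geom. Topol. 4 (2000).

[HT] M. Handel, W. Thurston, *Anosov flows on new three manifolds*, Invent. Math. 59 (1980).

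[Hu] Y. Hu, *Euler class of taut foliations and Dehn filling*, Comm. Anal. Geom. 31 (2023).

[Mi] Y. Mitsumatsu, *Anosov flows and non-Stein symplectic manifolds*, Ann. Inst. Fourier 45 (1995).

[Pl] J. Plante, *Anosov flows, transversely affine foliations, and a conjecture of Verjovsky*, J. London Math. Soc. 23 (1981).

[PS] T. Pinsky, F. Salmoiraghi, *New Anosov flows via bicontact structures*, arXiv:2603.22250.

[Ro] R. Roberts, *Taut foliations in punctured surface bundles, I and II*, Proc. London Math. Soc. 82 and 83 (2001).

[Sh] M. Shannon, *Dehn surgeries and smooth structures on 3-dimensional transitive Anosov flows*, PhD thesis, 2020.

[St] J. Stallings, *Constructions of fibred knots and links*, Proc. Sympos. Pure Math. 32, Part 2, Amer. Math. Soc., 1978.

[Th] W. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes, 1979.

[Wo] J. Wood, *Bundles with totally disconnected structure group*, Comment. Math. Helv. 46 (1971).

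[Woj] M. Wojtkowski, *Magnetic flows and Gaussian thermostats on manifolds of negative curvature*, Fund. Math. 163 (2000).

[Yu] B. Yu, *Anosov flows on Dehn surgeries on the figure-eight knot*, Duke Math. J. 172 (2023); arXiv:2103.16348.
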